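# The Grothendieck–Serre conjecture over regular bases of dimension at most three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Grothendieck–Serre conjecture for all reductive groups over regular semilocal rings of dimension two and over excellent ones of dimension three, with no restriction on ramification. More generally, we prove it for semilocal rings of any dimension that are geometrically regular over such a ring. We also prove it over every regular local ring for many simple groups, away from their torsion primes.

## 1. Introduction

Let $R$ be a regular semilocal domain with fraction field $K$, and let $G$ be a reductive $R$-group scheme. The Grothendieck–Serre conjecture predicts that a $G$-torsor which is trivial over $K$ is trivial.

**Previous results.** Fedorov and Panin [FP] proved this when $R$ contains an infinite field, and Panin [Pa] when it contains any field. Dimension one, and hence the Henselian case, is due to Nisnevich [Ni] and Guo [Gu1]. After work of Česnavičius [Če1], Guo–Liu [GL] and Česnavičius–Fedorov [ČF], Liu [Li] recently proved the conjecture whenever $R$ is geometrically regular over a Dedekind ring. This includes all unramified regular local rings.

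For the remaining ramified rings, the results known to me concern special groups:

- tori [CS];
- some classical groups in low dimension (see [BFP]);
- quasi-split groups in dimension two ([Ni], [Gu2]);
- $\mathrm{SO}(q)$ when $2\in R^\times$ (Tursunbaev [Tu]).

To my knowledge, the case of general $G$ was open already in dimension two.

**Theorem 1.** *Let $S$ be a regular ring which either has dimension at most $2$, or is excellent of dimension $3$. Let $R$ be a Noetherian semilocal domain that is flat over $S$ with geometrically regular fibres. Then for every reductive $R$-group scheme $G$, the map*
$$H^1_{\text{ét}}(R,G)\longrightarrow H^1_{\text{ét}}(K,G)$$
*is injective.*

The case $\dim S=0$ is the theorem of Fedorov–Panin and Panin, and the case $\dim S=1$ is Liu's theorem. **The cases $\dim S=2$ and $\dim S=3$ are new, already for $R=S$.** There is no hypothesis on residue fields or isotropy, and $G$ need not come from $S$.

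For example, the theorem covers all local rings of regular arithmetic surfaces and threefolds. For every $n\ge3$ and every $g\in(x_1,x_2,x_3)^2$, it covers the local ring at the origin of
$$\mathbb Z_p[x_1,\dots,x_n]/(p-g(x_1,x_2,x_3)).$$

A much shorter argument, based on the method of [Tu], gives a complement with no hypothesis on the ring.

**Theorem 2.** *Let $R$ be any regular local ring, of residue characteristic $p>0$. Let $G$ be a simply connected or adjoint $R$-group with irreducible root system. Assume one of the following:*

1. *$G$ has type $A_n$ and $p\nmid 2(n+1)$;*
2. *$G$ has type $B_n$, $C_n$, $G_2$, or $D_n$ with $n\ge5$, and $p\ne2$;*
3. *$G$ is quasi-split of type $D_4,F_4,E_6$ or $E_7$, and $p\ge5$.*

*Then every generically trivial $G$-torsor is trivial.*

The full conjecture is not proved here.

**Method.** Call an $R$-scheme *good* if it maps to a smooth $\mathbb Z$-scheme on which the torsor is defined and generically trivial (see §2). Some modification of $\operatorname{Spec}R$ is good, and by Liu's theorem it suffices to show that $\operatorname{Spec}R$ is good. The main new result, Theorem 5.1, says that goodness descends along certain birational maps with rational curves as fibres. It is proved with a space of sections, which §§3–4 make unobstructed. In §6, a version of MacLane's key polynomial argument [Ma] replaces resolution of singularities in the directions smooth over $S$. Resolution is needed only on $S$ itself.

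**Cited results.** A *modification* is a projective birational morphism of integral schemes. Besides standard facts, we use the following results. The first two are from recent preprints.

- **(L)** [Li] Over a Noetherian semilocal ring that is flat and geometrically regular over a Dedekind ring, generically trivial torsors under reductive groups are trivial.
- **(N)** [Na, Thm. 1.2] A reductive group scheme split by a finite étale cover is a fibrewise dense open subscheme of a smooth projective scheme to which left and right translations extend.
- **(P)** For a domain $S$ as in Theorem 1, every modification of $\operatorname{Spec}S$ is dominated by a sequence of blow-ups in regular centres. See [SP, 0AHI] in dimension two, and [CP, Prop. 4.4] or [CJS] in dimension three.

## 2. Good schemes

Fix a regular semilocal domain $R$, a reductive $R$-group $G$ and a right $G$-torsor $E$. Put $X=\operatorname{Spec}R$. Let $\mathbb Z'$ be obtained from $\mathbb Z$ by inverting the integers that are units in $R$. It has finitely many primes.

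**Lemma 2.1.** *The pair $(G,E)$ is pulled back from a pair, again written $(G,E)$, on a smooth affine $\mathbb Z'$-scheme $B$ with the following properties.*

*(a) There is a closed embedding $G\subset \mathrm{GL}_{r,B}$ with affine quotient $Q=\mathrm{GL}_r/G$. If $o\in Q(B)$ is the base point, then $E=\{g: go=e\}$ for some $e\in Q(B)$.*

*(b) $E$ is a fibrewise dense open subscheme of a smooth projective $B$-scheme $\bar E$.*

*Proof.* Let $G_0$ be the split form of $G$. Since $R$ is normal, the outer monodromy of $G$ is a finite group $\Gamma$. So $(G,E)$ is defined by a torsor under $H=G_0\rtimes(G_0^{\rm ad}\rtimes\Gamma)$. Embed $H$ in $\mathrm{GL}_{N,\mathbb Z'}$. The quotient $B=\mathrm{GL}_N/H$ is smooth and affine [Al, §9]. As $R$ is semilocal, every $H$-torsor over $R$ is pulled back from $\mathrm{GL}_N\to B$.

Now shrink $B$ around the images of the closed points of $X$. We may then assume that a finite étale cover splits $G$ and trivializes $E$ [SGA3, XXIV, §4.1]. Weil restriction from this cover gives a faithful representation of $G$. After further shrinking, this vector bundle and its twist by $E$ are free. Together with [Al, §9], this gives (a).

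For (b), twist the compactification (N) by $E$. The twist is projective after a finite étale cover, hence projective (compare [Če2, Prop. 6.2.4]). ∎

**Definition.** A *splitting scheme* is a smooth quasi-projective $B$-scheme $V$ such that $E$ is trivial over a dense open subset of $V$. An $X$-scheme is *good* if it admits a $B$-morphism to a splitting scheme.

The scheme $\bar E$ is a splitting scheme. So is any smooth quasi-projective scheme over a splitting scheme. An $X$-scheme that maps to a good one is good.

By (L), $E$ is trivial over the semilocal ring of any finite set of points of a splitting scheme. In particular:

$$\text{if } X \text{ is good, then } E \text{ is trivial over } X.\tag{2.2}$$

Call an open $W\subset V$ *trivializing* if $E_W$ is trivial and $W$ is dense in every fibre of $V\to\operatorname{Spec}\mathbb Z'$. By the same remark, every splitting scheme has a trivializing open.

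## 3. Moving the poles of a trivialization

The next proof uses excision in the style of [CO] and [ČF], and Quillen's rescaling trick [Qu].

**Lemma 3.1.** *Let $W$ be a trivializing open of a splitting scheme $V$, and let $x\in V$. There are a line bundle $\mathbb L\to V$ and an open $W_1\subset\mathbb L$ such that $E$ is trivial on $W_1$, and $W_1$ contains the zero section over $W$ and meets the fibre over $x$.*

*Proof.* We may assume $V$ connected. Choose $\sigma\in E(W)$ and enlarge $W$ to the domain of definition of $\sigma$. Since $E$ is affine, $V\setminus W$ is then a divisor. We may assume that it contains $x$. Let $(A,\mathfrak m,k)$ be the local ring of $x$, and let $f\in A$ be an equation of this divisor.

*Step 1: a curve.* The $A$-scheme $V_A=V\times_{\mathbb Z'}\operatorname{Spec}A$ has a diagonal section. Choose étale coordinates $u_1,\dots,u_n$ on a neighbourhood of this section, vanishing along it. The pullback of $f$ from the first factor is nonzero in the completed local ring $k[[u_1,\dots,u_n]]$ of the closed fibre, because $W$ is fibrewise dense. It stays nonzero after a substitution $u_i=t_0^{e_i}$ with $e_1\gg\dots\gg e_n>0$.

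Pulling back along this substitution gives a smooth $A$-curve $C$, a section $\Delta$ with local equation $t_0$, and a map $v:C\to V$ extending the natural map $\Delta\to V$.

The groups $v^*G$ and $G_A\times_AC$ agree along $\Delta$, and their isomorphism scheme is smooth over $C$. After replacing $C$ by an étale neighbourhood of $\Delta$, we identify them compatibly with the identity along $\Delta$.

Let $A_2$ be the local ring of $C$ at the closed point of $\Delta$, and put $f_2=v^*f$. Then $f_2\notin\mathfrak mA_2$, and $f_2$ restricts to $f$ on $\Delta$.

*Step 2: excision.* By Zariski's main theorem, $A_2/f_2=N_{\mathfrak n}$ for a finite $A$-algebra $N$ and a maximal ideal $\mathfrak n$. The kernel of the surjection $N\to N_{\mathfrak n}/t_0=A/f$ is generated by $t_0$ at $\mathfrak n$. It is the unit ideal at the other maximal ideals, since $A/f$ is local. As $N$ is semilocal, this kernel has a generator. Lift its image in $N_{\mathfrak n}$ to an element $t\in t_0A_2^\times$.

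The map $A_1:=A[t]_{(\mathfrak m,t)}\to A_2$ is essentially étale. The only maximal ideal of $N$ containing the chosen generator is $\mathfrak n$, so $N_{\mathfrak n}$ is finite over $A_1$. By Nakayama's lemma, $A_1\to A_2/f_2$ is surjective. Let $J$ be its kernel.

The essentially étale local map $A_1/J\to A_2/JA_2$ has a retraction, so it is an isomorphism. Hence $JA_2=f_2A_2$. By faithful flatness $J=(f_1)$ is principal, and $A_1/f_1\cong A_2/f_1A_2$.

*Step 3: a deformation of $\sigma$.* Glue $v^*E$ over $A_2$ to the trivial torsor over $A_1[1/f_1]$ by means of $v^*\sigma$ [SP, 05ES]. This gives a $G_A$-torsor over $A_1$ with a section over $A_1[1/f_1]$. At $t=0$ this pair restricts to $(E_A,\sigma)$.

By (L) the glued torsor is trivial. So it is isomorphic to $E_A\times_AA_1$, by an isomorphism that is the identity at $t=0$. Clearing denominators, we obtain
$$F\in A[t]\setminus\mathfrak mA[t],\qquad F(0)\in fA^\times,\qquad \Sigma\in E(A[t][1/F]),\qquad \Sigma|_{t=0}=\sigma .$$

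*Step 4: globalization.* Spread these data out over an affine neighbourhood $U=\{q\neq0\}$ of $x$, where $q$ is a section of an ample line bundle $H$. Over $U\cap W$, put $F_1=F/F(0)$ and write $\Sigma=\sigma g$, so that $g(0)=1$. The entries of $g-1$ and $g^{-1}-1$ have the form $tP(t)/F_1^{j}$, with $P$ a polynomial over $\mathcal O(U\cap W)$.

Let $\mathbb L$ be the total space of $H^{-m}$, with tautological section $t'$, and set $t=q^mt'$. This identifies $\mathbb L|_U$ with $U\times\mathbb A^1$. For $m\gg0$, the polynomials $F_1-1$ and $tP(t)$ extend to functions on $\mathbb L|_W$ that vanish on the zero section. Thus $\Sigma$ is regular on
$$W_1=\{F_1\ne0\}\cap\mathbb L|_W\ \ \cup\ \ \{F\ne0\}\cap\mathbb L|_U .$$
This open set has the required properties. ∎

For the rest of this section, let $Y_2\to Y_1$ be a morphism of projective $X$-schemes with fibres of dimension at most one. Fix an embedding $Y_2\subset\mathbb P^N_R$. A *curve* means a one-dimensional irreducible component of the fibre over a closed point of $Y_1$.

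For an open $U\subset Y_2$, let $\mathcal C(U)$ be the set of curves disjoint from $U$. It consists of exactly the curves contained in the closure of its union. Since $Y_2$ is Noetherian, the sets $\mathcal C(U)$ satisfy the descending chain condition.

**Lemma 3.2.** *Given an open $U\subset Y_2$ and a curve $C_0$, there is a closed set $H\not\supset C_0$ such that every curve meeting $U$ meets $U\cap H$.*

*Proof.* The fibres have finitely many Hilbert polynomials. So by Bézout's theorem there is a number $b$ such that $C\setminus U$ has at most $b$ points for every curve $C$ meeting $U$.

For each closed point $\operatorname{Spec}k$ of $X$, use prime avoidance to choose $bN+1$ hypersurfaces in $\mathbb P^N_k$ such that none contains $C_0$ and no $N+1$ have a common point. Each of them meets every curve $C\subset\mathbb P^N_k$. If $C$ meets $U$, at most $bN$ of them meet $C\setminus U$. Let $H$ be the intersection of $Y_2$ with the union of all these hypersurfaces. ∎

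**Proposition 3.3.** *If $Y_2$ is good, there are a splitting scheme $V$, a map $\phi:Y_2\to V$ and an effective Cartier divisor $D\subset V$ such that $E$ is trivial on $V\setminus D$ and $\phi^{-1}(D)$ contains no curve.*

*Proof.* First choose a form $\beta$ of some positive degree $n$ with $\mathcal C(\{\beta\ne0\})$ minimal. This set is empty. Otherwise take $C_0$ in it, and take $H$ as in Lemma 3.2 for $U=\{\beta\ne0\}$. Adding to a high power of $\beta$ a form that vanishes on $H$ but not on $C_0$ would contradict minimality. So the affine scheme $T=\{\beta\neq0\}\subset Y_2$ meets every curve.

Now choose a map $\phi:Y_2\to V$ to a splitting scheme, and a trivializing open $W\subset V$, with $\mathcal C(\phi^{-1}W)$ minimal. Suppose that this set contains a curve $C_0$, with generic point $\eta$. Apply Lemma 3.1 to $x=\phi(\eta)$, and Lemma 3.2 to $U=T\cap\phi^{-1}W$.

The sections of $\phi^*\mathbb L$ over $T$ that vanish on $H\cap T$ take infinitely many values at $\eta$. Only finitely many values lie outside $W_1$. Choose such a section $t$ with $t(\eta)\in W_1$. Then $t^{-1}(W_1)$ meets $C_0$. It also contains $U\cap H$, so it meets every curve that meets $\phi^{-1}W$.

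Write $t=\alpha/\beta^j$ with $\alpha\in H^0(Y_2,\phi^*\mathbb L(nj))$. Let $V'$ be the total space of $(\mathbb L\boxtimes\mathcal O(nj))\oplus\mathcal O(n)$ over $V\times\mathbb P^N$, with fibre coordinates $(a,b)$. Put
$$W'=\{b\ne0,\ a/b^j\in W_1\}.$$
This is a trivializing open of $V'$. The map $\phi':Y_2\to V'$ given by $\phi$, the embedding in $\mathbb P^N$ and $(\alpha,\beta)$ satisfies $\phi'^{-1}W'=t^{-1}W_1$. This contradicts minimality.

So $\phi^{-1}W$ meets every curve. Take for $D$ the polar divisor of a section of $E_W$. ∎

## 4. Making the tangent bundle positive

The poles of a trivialization depend only on a finite-order neighbourhood of the polar divisor. We keep that neighbourhood and replace the rest of $V$ by an open subset of a homogeneous space.

**Proposition 4.1.** *Let $V$ be a splitting scheme, and let $D\subset V$ be an effective Cartier divisor such that $E$ is trivial on $V\setminus D$. There are a splitting scheme $V^+$, a map $j:V\to V^+$ and an exact sequence of vector bundles*
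$$0\to\mathcal T_1\to j^*T_{V^+/B}\to\mathcal T_2\to0$$
*in which $\mathcal T_1$ and $\mathcal T_2$ are generated by their global sections at every point of $V\setminus D$.*

*Proof.* All products and tangent bundles in this proof are over $B$.

*Step 1: preparation.* Write $\mathcal O(D)=\psi^*\mathcal O(1,-1)$ for a map $\psi:V\to\Pi=\mathbb P^a\times\mathbb P^b$. Let $V'\to V\times\Pi$ be the $\mathbb G_m$-torsor of isomorphisms $\mathcal O(D)\to\mathcal O(1,-1)$. The smooth map $V'\to V$ has a section, so it suffices to treat $V'$ and the pullback of $D$. We rename these $V$ and $D$.

Let $M_0$ be the total space of $\mathcal O(1,-1)$. The canonical section of $\mathcal O(D)$ now gives a map $\delta:V\to M_0$, under which the zero section pulls back to $D$. The group $\mathrm{GL}_{a+1}\times\mathrm{GL}_{b+1}$ acts compatibly on $V$ and $M_0$. Its Lie algebra spans $T_{M_0}$ off the zero section. Hence:

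$$\text{global vector fields on } V \text{ generate } \delta^*T_{M_0}\text{ over } V\setminus D. \tag{4.2}$$

Choose $\sigma\in E(V\setminus D)$ and view it as a matrix by Lemma 2.1(a). Choose $k\ge1$ such that the poles of $\sigma$ and $\sigma^{-1}$ are bounded by $kD$. For each of finitely many algebra generators $q$ of $\mathcal O(Q)$, write
$$q(ge)-q(o)=\Phi_q(g,g^{-1}),$$
where $\Phi_q$ is a polynomial over $\mathcal O(B)$. Let $\nu\geq1$ bound the degrees of the $\Phi_q$, and put $m=k(\nu+2)$.

*Step 2: a dilatation.* Having fixed $m$, choose an immersion $V\subset\mathbb P^n$ such that $\mathcal O_V(1)(-mD)$ is globally generated. Together with $\delta$, it makes $V$ a closed subscheme of an open set $M\subset M_0\times\mathbb P^n$. Let $I$ be its ideal. Let $H\subset M$ be the preimage of the zero section of $M_0$, with local equations $d$ pulled back from $M_0$. Then $H\cap V=D$. Put
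$$M'=\operatorname{Spec}_M\mathcal O_M[I/d^m].$$

The map $M'\to M$ is an isomorphism over $M\setminus H$, and this open set is dense in $M'$. Points of $M'$ over $H$ lie over $D$. Near $D$, choose generators $y_1,\dots,y_c$ of $I$ with independent differentials. Since $(y_1,\dots,y_c,d)$ is a regular sequence, $M'$ is defined there by the equations $y_i=d^mz_i$. So $M'$ is smooth over $B$, and $V$ embeds in $M'$ as $\{z=0\}$.

If $\xi$ is a local vector field along $\mathbb P^n$, then $d^m\xi$ preserves $\mathcal O_{M'}$. This gives a map $T_{\mathbb P^n}|_V(-mD)\to T_{M'}|_V$, whose source is globally generated by the Euler sequence. Together with (4.2), this shows that $\mathcal T_2:=T_{M'}|_V$ is generated by global sections over $V\setminus D$.

*Step 3: extending the torsor.* Near a point of $D$, lift $\sigma^{-1}$ and $\sigma$ to matrices $\rho$ and $s$ with entries in $d^{-k}\mathcal O_M$. Work on $M'$ near $d=0$, where $I\mathcal O_{M'}\subset(d^m)$.

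The entries of $\rho s-1$ lie in $(d^{m-2k})$. So $\rho s$ is invertible, $\rho^{-1}$ has entries in $(d^{-k})$, and $\rho^{-1}-s$ has entries in $(d^{m-3k})$. Since $\sigma^{-1}e=o$, we have $\Phi_q(\rho,s)\in d^{-k\nu}I$. Moreover,
$$\Phi_q(\rho,\rho^{-1})-\Phi_q(\rho,s)\in(d^{\,m-3k-k(\nu-1)})=\mathcal O_{M'}.$$
Hence $\rho e$ is a regular section of $Q$. The fibre of $\mathrm{GL}_r\to Q$ over $\rho e$ is a $G$-torsor, and left multiplication by $\rho$ identifies $E$ with it off $H$.

For another lift $\rho'$, the matrix $\rho'\rho^{-1}=1+(\rho'-\rho)\rho^{-1}$ is regular, and so is its inverse. Therefore these local torsors glue with $E|_{M\setminus H}$ to a $G$-torsor $V^+\to M'$. Since $\rho\sigma=1$ on $V$, the section $\sigma$ extends to a lift $j:V\to V^+$ of $V\subset M'$.

The scheme $V^+$ is smooth and quasi-projective over $B$. It contains $E\times(M\setminus H)$ as a dense open, so it is a splitting scheme. The kernel of $j^*T_{V^+}\to\mathcal T_2$ is $\operatorname{Lie}(G)\otimes\mathcal O_V$, which is globally generated. ∎

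## 5. The descent theorem

A *rational family* is a flat projective morphism $\mathcal P\to\mathcal B$ together with a line bundle $\mathcal L$ on $\mathcal P$, such that:

- $\mathcal B$ is smooth and quasi-projective over $\mathbb Z$;
- every fibre $C$ has dimension one, $H^1(C,\mathcal O_C)=0$, and $\mathcal L|_C$ is globally generated;
- over each generic point of $\mathcal B$, the pair $(\mathcal P,\mathcal L)$ is $(\mathbb P^1,\mathcal O(1))$.

The fibres need not be reduced.

**Theorem 5.1.** *Let $Y_1$ be a projective $X$-scheme with a map to the base $\mathcal B$ of a rational family, and put $P=\mathcal P\times_{\mathcal B}Y_1$. Let $Y_2\subset P$ be an effective Cartier divisor cut out by a section $\tau$ of $\mathcal L_P$. If $Y_2$ is good, then $Y_1$ is good.*

*Proof.* We use the following observation repeatedly. On a fibre of $P\to Y_1$, a coherent sheaf that is generated by global sections outside a finite set has $H^1=0$.

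*Step 1: making $\tau$ universal.* By the observation, the direct image of $\mathcal L$ is a vector bundle whose formation commutes with base change. Replace $\mathcal B$ by the product of $B$ with the total space of this bundle. Now $\mathcal B$ is smooth over $B$, the map $Y_1\to\mathcal B$ is a $B$-map, and $\tau$ is defined on $\mathcal P$. Its zero scheme $\mathcal Y\subset\mathcal P$ is a Cartier divisor. Over each generic point of $\mathcal B$, it is a single rational point.

*Step 2: choosing the target.* Propositions 3.3 and 4.1 and the observation give a map $\phi:Y_2\to V$ to a splitting scheme such that
$$H^1(Y_{2,y},\phi^*T_{V/B})=0\quad\text{for every closed point } y\in Y_1. \tag{5.2}$$

Let $H$ be very ample on $V$. Choose an ample line bundle $\mathcal A$ on $P$ such that $\mathcal A|_{Y_2}\otimes\phi^*H^{-1}$ is globally generated. Generating sections define a map from $Y_2$ to a projective space. Replace $V$ by its product with that space, and $H$ by $H\boxtimes\mathcal O(1)$. This preserves (5.2), and now $\phi^*H=\mathcal A|_{Y_2}$.

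Pass to powers of $H$ and $\mathcal A$ such that $H^0(P,\mathcal A)\to H^0(Y_2,\mathcal A)$ is onto and $\mathcal A\otimes\mathcal L^{-1}$ is generated by sections $s_i$. Embed $V$ by sections of $H$, and lift their pullbacks to $P$. Add further coordinates which are $0$ on $V$ and $\tau s_i$ on $P$. We obtain an immersion $V\subset\mathbb P^n_B$ and an extension $\tilde\phi:P\to\mathbb P^n_B$ of $\phi$ with $\tilde\phi^*\mathcal O(1)=\mathcal A$.

*Step 3: a second dilatation.* Let $\bar V$ be the closure of $V$. Remove $(\bar V\setminus V)\times_B\mathcal Y$ from $\mathbb P^n_B\times_B\mathcal P$. In the remaining open set, let $\mathcal I$ be the ideal of $V\times_B\mathcal Y$, and put $V'=\operatorname{Spec}\mathcal O[\mathcal I/\tau]$.

Over $\mathcal P\setminus\mathcal Y$, the scheme $V'$ is the trivial $\mathbb P^n$-bundle. If $(x,y)$ are étale coordinates on $\mathbb P^n_B$ with $V=\{y=0\}$, then $V'$ is given locally by $y_i=\tau z_i$. Thus $V'\to\mathcal P$ is smooth, with coordinates $(x,z)$, and $V'_{\mathcal Y}$ maps to $V$. Since $\tau\partial_{y_i}=\partial_{z_i}$, there is an exact sequence on $V'$, with pullbacks understood:
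$$T_{\mathbb P^n_B/B}\otimes\mathcal L^{-1}\longrightarrow T_{V'/\mathcal P}\longrightarrow T_{V/B}|_{V'_{\mathcal Y}}\longrightarrow0. \tag{5.3}$$

The section $\tau$ is a nonzerodivisor on $P$, and $\tilde\phi$ maps $Y_2$ into $V$. So $\tilde\phi$ lifts to a $\mathcal P$-map $s:P\to V'$. Pull (5.3) back to the fibre $P_y$ over a closed point $y\in Y_1$. The first term becomes globally generated, and the last has no $H^1$ by (5.2). Since $P_y$ has dimension one,
$$H^1(P_y,s^*T_{V'/\mathcal P})=0. \tag{5.4}$$

*Step 4: the space of sections.* Consider the functor on $\mathcal B$-schemes $T$ of sections of $V'_T\to\mathcal P_T$. It is represented by an open subscheme of a Hilbert scheme, hence by a disjoint union of quasi-projective $\mathcal B$-schemes. The section $s$ maps $Y_1$ to this scheme.

The groups (5.4) are the obstruction spaces. So the closed points of $Y_1$, and hence all of $Y_1$, map into the locus that is smooth over $\mathcal B$. Let $V_1$ be a quasi-compact open subset of this locus containing the image. It is smooth and quasi-projective over $B$.

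A generic point $\xi$ of $V_1$ lies over a generic point of $\mathcal B$. Evaluating the corresponding section at the rational point $\mathcal Y_\xi$ gives a $B$-map $\xi\to V$. By (L), $E$ is trivial over every local ring of $V$, so it is trivial over $\xi$. Thus $V_1$ is a splitting scheme, and $Y_1$ is good. ∎

In the next two sections $X$ is flat over an integral affine scheme. We call a scheme over that base *good* if its pullback to $X$ is good. Flat base change preserves effective Cartier divisors, so Theorem 5.1 applies in this setting too.

## 6. Removing a polynomial variable

**Proposition 6.1.** *Let $T$ be an integral affine Noetherian scheme, let $\mathbb A=\mathbb A^1_T$, and let $X\to\mathbb A$ be flat. If some modification of $\mathbb A$ is good, then $\mathbb A\times_TT'$ is good for some modification $T'\to T$.*

*Proof.* Let $L$ be the function field of $T$, and let $z$ be the coordinate on $\mathbb A$. For a subgroup $\Lambda\subset L(z)^\times$, a *$\Lambda$-model* is the closure in $\mathbb A\times(\mathbb P^1)^h$ of the graph of finitely many elements of $\Lambda$. The closure of the graph of a rational map $(\lambda_0:\dots:\lambda_N)$ with all $\lambda_i\in\Lambda$ is dominated by the $\Lambda$-model of the ratios $\lambda_i/\lambda_j$. So some $L(z)^\times$-model is good, and we need a good $L^\times$-model.

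Well-order the monic irreducible polynomials in $L[z]$ by nondecreasing degree, beginning with $z$. Fix one of them, $f$, of degree $n$. Let $\Lambda$ be the group generated by $L^\times$ and the predecessors of $f$. Each model involves only finitely many irreducible polynomials, so by well-ordering it suffices to prove:

> If some $\Lambda f^{\mathbb Z}$-model $Y$ is good, then some $\Lambda$-model is good.

Let $Y$ be defined by the functions $\lambda_jf^{k_j}$ for $1\le j\le h$, where $\lambda_j\in\Lambda$. We may assume $k_j\ge0$.

*Step 1: toric rational families.* Let $I\subset\Lambda$ be a finite set containing the $\lambda_j$. If $f\ne z$, we also require that it contain $z^n$ and $f-z^n$. Consider the torus over $\mathbb Z$ with independent coordinates $[\lambda]$, for $\lambda\in I$, and one more coordinate $w$.

For a character $\chi$, write $\langle\chi\rangle$ for the corresponding linear function on $\mathbb R^I\times\mathbb R$. Write $\bar\chi\in L(z)^\times$ for its value under $[\lambda]\mapsto\lambda$, $w\mapsto f$. Abbreviate $\langle[\lambda]\rangle$ to $\langle\lambda\rangle$. Put $c=0$ if $f=z$, and otherwise put
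$$c=\max\ \{\min(\langle\mu\rangle,\langle\mu'\rangle):\ \mu,\mu'\in I,\ f=\mu+\mu'\}.$$

Let $\Delta$ be a smooth projective fan on $\mathbb R^I$ such that, on each cone, the functions
$$0,\qquad \langle\lambda\rangle\ \ (\lambda\in I),\qquad -\langle\lambda_j\rangle/k_j\ \ (k_j>0)$$
are totally ordered. The pairs $i=(I,\Delta)$ form a directed set under enlarging $I$ and refining $\Delta$.

Let $\mathcal B_i$ be the toric scheme of $\Delta$. Cutting the cones $\delta\times\mathbb R$, for $\delta\in\Delta$, along the graph of $c$ defines a $\mathbb P^1$-bundle $\mathcal P_i^0\to\mathcal B_i$. Put $\xi_j=[\lambda_j]w^{k_j}$. Cutting further along the hyperplanes $\langle\xi_j\rangle=0$ defines a projective toric modification $\mathcal P_i\to\mathcal P_i^0$, on which each $\xi_j$ is a morphism to $\mathbb P^1$. Let $\mathcal L$ be the pullback of the line bundle of the zero section of $\mathcal P_i^0$.

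Then $(\mathcal P_i\to\mathcal B_i,\mathcal L)$ is a rational family. Indeed, each cone is the region over some $\delta$ between two ordered graphs, one of which may be at infinity. As $\delta$ is smooth, each $w$-homogeneous piece of the coordinate ring of this cone is zero or free of rank one over the coordinate ring of $\delta$. This proves flatness.

The part of the fan over $\delta$ has convex support, so the higher direct images of $\mathcal O_{\mathcal P_i}$ vanish. (This is [Fu, §3.5]; the computation is valid over $\mathbb Z$.) Base change gives $H^1(\mathcal O)=0$ on the fibres. The conditions on $\mathcal L$ are clear.

Let $Z_i$ be the closure of the graph of $\mathbb A\dashrightarrow\mathcal B_i$. It is dominated by a $\Lambda$-model. The equation $w=f$ defines a map $Z_i\to\mathcal P_i^0$ that avoids the section at infinity. This is clear if $f=z$. Otherwise, on each cone we have $c=\langle\mu\rangle\le\langle\mu'\rangle$ for some decomposition $f=\mu+\mu'$. The fibre coordinate $w/[\mu]$ then pulls back to the regular function $1+\mu'/\mu$.

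Put $Y_i=Z_i\times_{\mathcal P_i^0}\mathcal P_i$. It is the zero scheme of a nonzero section of $\mathcal L$ on the integral scheme $Z_i\times_{\mathcal B_i}\mathcal P_i$. By Theorem 5.1, it now suffices to show that for some $i$ the map
$$Y_i\to\mathbb A\times(\mathbb P^1)^h$$
given by the $\xi_j$ factors through $Y$. This needs proof, because $Y_i$ may have extra components.

*Step 2: reduction to one valuation.* For $i'\ge i$ the function $c$ increases, so there are compatible maps $Y_{i'}\to Y_i$. Let $v$ be a valuation of $L(z)$ that is nonnegative on $\mathcal O(\mathbb A)$. Let $A_i$ be the local ring of $Z_i$ at the centre of $v$.

It suffices to obtain the factorization over $\operatorname{Spec}A_i$ for some $i$ depending on $v$. By properness of $Y_i\to Z_i$, it then holds over a neighbourhood of the centre. Quasi-compactness of the space of valuations then gives a single $i$ that works everywhere.

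Let $\delta_i$ be the smallest cone whose chart contains the image of the centre, and let $M_i$ be the monoid of characters regular on this chart. Write $c=\langle\chi_i\rangle$ on $\delta_i$, and let $N_i$ be the monoid generated by $M_i$ and $w/\chi_i$.

Fix signs $\epsilon_j=\pm1$, that is, a standard affine chart of $(\mathbb P^1)^h$. Let $N_i'$ be the saturation of the monoid generated by $N_i$ and the $\xi_j^{\epsilon_j}$. The corresponding chart of $Y_i\times_{Z_i}\operatorname{Spec}A_i$ has coordinate ring $A_i\otimes_{\mathbb Z[N_i]}\mathbb Z[N_i']$.

Let $A,M,N,N'$ denote the unions over all $i$. Then $M$ consists of the characters $\chi$ not involving $w$ with $v(\bar\chi)\ge0$. The ring $A$ is the localization of $\mathcal O(\mathbb A)[\lambda\in\Lambda: v(\lambda)\ge0]$ at the centre of $v$. In each chart, the ideal of $Y$ is finitely generated and maps to zero in $L(z)$. So it is enough to prove that
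$$A\otimes_{\mathbb Z[N]}\mathbb Z[N']\longrightarrow L(z)\quad\text{is injective.}\tag{6.2}$$

*Step 3: division by $f$.* Let $J$ be the increasing union of the ideals $(f/\bar\chi_i)A$. We claim:
$$\text{if } J\ne A,\text{ then } A\subset L[z]_{(f)}\ \text{ and }\ A\cap fL[z]_{(f)}\subset J.\tag{6.3}$$

If $f=z$, then $A$ is a localization of a polynomial ring over a valuation ring of $L$, and $J=zA$. The claim is then clear.

Suppose $f\neq z$ and $J\neq A$. Then $\Theta=\Lambda\cap(1+J)$ is a group. If $f=\mu-\mu'$ with $\mu,\mu'\in\Lambda$, then $\mu\equiv\mu'$ modulo $\Theta$. Indeed, if for instance $v(\mu)\le v(\mu')$, the definition of $c$ gives $1-\mu'/\mu=f/\mu\in J$.

For $s\in L[z]_{(f)}$, let $r(s)$ be the polynomial of degree less than $n$ congruent to $s$ modulo $f$. All nonzero polynomials of degree less than $n$ lie in $\Lambda$. For two of them, $a$ and $b$, write $ab=qf+r(ab)$. Either $q=0$, or $q\in\Lambda$ and $f=ab/q-r(ab)/q$. In both cases $ab\equiv r(ab)$ modulo $\Theta$.

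It follows that $\lambda\mapsto\lambda/r(\lambda)$ is a homomorphism $\Lambda\to\Lambda/\Theta$. It is trivial on polynomials of degree less than $n$. It is also trivial on any monic $f'\in\Lambda$ of degree $n$, because $f=f'-r(f')$. These elements generate $\Lambda$. Hence $r(\lambda)\in\lambda(1+J)$ for all $\lambda\in\Lambda$.

Consequently, if $s$ is a sum of elements of $\Lambda$ of nonnegative valuation, then $r(s)\in A$ and $s\equiv r(s)$ modulo $J$. Since $z\in\Lambda$, every element of $A$ is a quotient $s/u$ of two such sums with $u\in A^\times$. As $u\notin J$, we have $r(u)\ne0$. If $r(s)=0$, then $s\in J$. This proves (6.3).

*Step 4: proof of (6.2).* An element of the kernel is a sum of terms $s\otimes\chi w^k$, where $\chi$ does not involve $w$. Two terms with the same $k$ can be merged, since $\chi/\chi'$ or its inverse lies in $M$.

Suppose that more than one term remains, and let $s\otimes\chi w^k$ be the term with least $k$. Then $s\in J$. This is trivial if $J=A$, and otherwise follows from (6.3), since the sum vanishes in $L(z)$. Write $s=s'f/\bar\chi_i$. Then
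$$s\otimes\chi w^k=s'\otimes\chi\chi_i^{-1}w^{k+1}.$$
Repeating this, we reach a single term. Its coefficient is zero, because its image in $L(z)$ is zero. This proves (6.2) and the proposition. ∎

## 7. Bases of dimension at most three

**Proposition 7.1.** *Let $S$ be a semilocal domain as in Theorem 1, and let $X\to\operatorname{Spec}S$ be flat. If some modification of $\operatorname{Spec}S$ is good, then $X$ is good.*

*Proof.* Let $Y$ be a modification of $\operatorname{Spec}S$. Call an ideal $J\subset\mathcal O_Y$ *simple* if there are global sections $a,b$ of line bundles $L_1,L_2$ which, near $V(J)$, form a regular sequence generating $J$. We first show:
$$\text{if } J\text{ is simple and }\operatorname{Bl}_JY\text{ is good, then } Y\text{ is good.}\tag{7.2}$$

Consider the Cartier divisor $Y_2=\{av=bu\}$ in the bundle of lines in $L_1\oplus L_2$. Over a neighbourhood of $V(J)$ it equals $\operatorname{Bl}_JY$. Away from $V(J)$ the blow-up is an isomorphism. So $Y_2$ maps to $\operatorname{Bl}_JY$ and is good. Each $L_i$ is a difference of globally generated line bundles. Hence the $\mathbb P^1$-bundle and $\mathcal O(Y_2)$ are pulled back from a rational family over a product of projective spaces. Theorem 5.1 gives (7.2).

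By (P), it remains to prove the following. If $Y$ is regular and $Z\subset Y$ is regular and irreducible of codimension at least two, then $\operatorname{Bl}_ZY$ is dominated by a sequence of blow-ups of simple ideals.

Below, sections are sections of high powers of a very ample bundle $\mathcal O(1)$. By Serre vanishing, we may prescribe their jets at finitely many closed points.

*Case 1: $Z$ has codimension two and finitely many closed points.* Choose two sections generating $I_Z$ at these points. They show that $I_Z$ is simple. This argument only needs $Z$ to be a local complete intersection.

*Case 2: $Z$ is a point of codimension three.* Choose sections $a,b,c$ that are regular parameters at $Z$, with $b$ not vanishing on any component of $V(a)$. Then $(a,b)$ is simple. Blow it up, and let $e$ be the canonical section of the exceptional divisor. The pullback of $I_Z$ is generated near its zero locus by the regular sequence $(e,c)$, so it is simple. Its blow-up dominates $\operatorname{Bl}_ZY$.

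*Case 3: $Z$ is a projective curve in a closed fibre.* Since $\dim Y\le3$, this is the only remaining case. The conormal bundle $\mathcal N$ of $Z$ has rank two.

Arbitrarily high twists of $\mathcal N$ have nowhere vanishing sections. To see this, write $\mathcal N$ as an extension of a line bundle $\mathcal N_2$ by a line bundle $\mathcal N_1$. Choose nonzero sections $s_0$ of some $\mathcal N_2(k)$ and $s_1$ of $\mathcal O_Z(1)$. For $j\gg0$, lift $s_0s_1^j$ to $\mathcal N(k+j)$. Then correct the lift by a section of $\mathcal N_1(k+j)$ so that it is nonzero at the zeros of $s_0s_1$.

We can therefore choose a section $a$ vanishing on $Z$ such that $V(a)$ is regular along $Z$ and has closed fibres of dimension at most one. Next choose a section $b$ vanishing on $Z$ such that:

- $a,b$ generate $I_Z$ at the generic point of $Z$;
- $b$ vanishes on no component of $V(a)$;
- $b$ vanishes on no curve other than $Z$ in the closed fibres of $V(a)$.

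Locally along $Z$, write $I_Z=(a,y)$ and $b\equiv yz \pmod a$. The residual ideal $J_0=((a,b):I_Z)$ equals $(a,z)$ there, and equals $(a,b)$ off $Z$. So $Z'=V(J_0)$ is a local complete intersection of codimension two with finitely many closed points. By Case 1, $J_0$ is simple. At the finitely many points of $Z\cap Z'$ the sequence $(a,y,z)$ is regular, and we may take $y$ there to be one global section.

Blow up $J_0$, with exceptional section $e$. The ideal $J_1=(a/e,b/e)$ is the unit ideal away from the preimage of $Z$. It is $(u,y)$ on the chart $a=zu$, and the unit ideal on the chart $z=au'$. So $J_1$ is simple.

Blow up $J_1$, with exceptional section $e'$. The pullback of $I_Z$ is $e'J_2$, where $J_2$ is as follows:

| Chart | $J_2$ |
|---|---|
| $a=zu,\ y=uy'$ | $(z,y')$ |
| $a=zu,\ u=yu''$ | $(1)$ |
| $z=au'$ | $(a,y)$ |

Thus $V(J_2)$ lies over $Z\cap Z'$ and has codimension two in a Cohen–Macaulay scheme. Near $V(J_2)$, the ideal $J_2$ is generated by the global sections $a/e'$ and $y/e'$. So $J_2$ is simple, and its blow-up dominates $\operatorname{Bl}_ZY$. ∎

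## 8. Proof of Theorem 1

For two $G$-torsors $E_1,E_2$, the scheme $\operatorname{Isom}(E_1,E_2)$ is a torsor under the reductive group $\operatorname{Aut}(E_1)$. So it suffices to show, for every reductive $G$, that a generically trivial torsor $E$ is trivial.

By Popescu's theorem [SP, 07GC] and a limit argument, we may assume that $R$ is a semilocalization of a smooth $S$-algebra. After localizing, $S$ is a semilocal domain. By the Chinese remainder theorem, there are $x_1,\dots,x_n\in R$ whose differentials form a basis of $\Omega_{R/S}$. Then $X$ is a localization of an integral affine scheme $X_1$ that is étale over $\mathbb A^n_S$.

The closure in $\bar E\times_BX$ of a point of $E(K)$ is a good modification of $X$. Extend it to a modification $Y\to X_1$. By Raynaud–Gruson flattening [RG, I.5.2.2], there is a modification $Y'\to\mathbb A^n_S$ over which the strict transform of $Y$ is flat. This strict transform is proper, flat and birational over $X_1\times_{\mathbb A^n_S}Y'$, hence isomorphic to it. Therefore $X\times_{\mathbb A^n_S}Y'$ is good.

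Apply Proposition 6.1 successively to the flat maps $X\to\mathbb A^i_S$, for $i=n,\dots,1$. It follows that $X\times_SS'$ is good for some modification $S'$ of $\operatorname{Spec}S$. By Proposition 7.1, $X$ is good. By (2.2), $E$ is trivial. ∎

## 9. Proof of Theorem 2

We use two facts about the groups in Theorem 2 over a field of characteristic zero.

- Every torsor is split by an extension whose degree involves only torsion primes of the group [Se, §§2.2–2.3]. Under our hypotheses this degree is prime to $p$.
- A torsor with a zero-cycle of degree one is trivial (Black [Bl]).

By (L), we may assume that $K$ has characteristic zero. Every regular local ring is a filtered colimit of regular local rings essentially of finite type over $\mathbb Z$ [Po], so we may assume that $R$ is one of these.

Write $R$ as a quotient of a local ring of a polynomial ring over $\mathbb Z$, and let $\tilde R$ be the completion of that ring along the kernel. It is an unramified regular local ring. Let $\tilde K$ be its fraction field. The map $X\to B$ lifts to $\operatorname{Spec}\tilde R$, since $B$ is smooth. If $G_R$ is quasi-split, so is $G_{\tilde R}$, since the scheme of Borel subgroups is smooth.

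By (L) and the two facts above, it suffices to find, for each prime $\ell\ne p$, a zero-cycle on $E_{\tilde K}$ of degree prime to $\ell$.

Consider projective $R$-schemes $Y$ with a map to $\bar E_R$ such that $Y$ is a local complete intersection over $R$ of virtual relative dimension zero, and $\deg Y_K$ is prime to $\ell$. One exists: by Gabber's theorem [IT, Thm. 2.4], the closure of a $K$-point of $E$ has a regular projective alteration of degree prime to $\ell$. Choose $Y$ so that the dimension $e$ of its closed fibre is minimal.

We show that $e=0$, following [Tu, Lemma 2.1], which treats $\ell=2$ and builds on work of Panin and Pimenov. Suppose $e>0$. Embed $Y$ in $M=\bar E_R\times\mathbb P^n$, and let $c$ be the relative dimension of $M$ over $R$. The embedding is regular of codimension $c$. So $\operatorname{Bl}_YM$ is a local complete intersection over $R$, with closed fibre of dimension at most $e+c-1$.

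Let $D$ be the exceptional divisor and $H$ an ample divisor on $M$. Choose $m$ divisible by $\ell$ such that $mH-D$ is very ample. Cut successively by $c$ sections of $k_i(mH-D)$, with each $k_i$ large and prime to $\ell$. Choose each section to be nonzero at the associated points of the previous intersection and at the generic points of its closed fibre.

The result is a local complete intersection of virtual relative dimension zero, whose closed fibre has dimension less than $e$. Its generic degree is
$$k_1\cdots k_c\,(m^cH_K^c-\deg Y_K),$$
which is prime to $\ell$. This contradicts minimality.

So $Y\subset M$ is a finite flat local complete intersection over $R$. The Hilbert scheme of $\bar E_{\tilde R}\times\mathbb P^n$ is smooth over $\tilde R$ at such a subscheme, so $Y$ lifts to $\tilde R$. This gives a zero-cycle of degree prime to $\ell$ on the smooth projective variety $\bar E_{\tilde K}$. It can be moved into the dense open subset $E_{\tilde K}$. ∎

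## References

[Al] J. Alper, Adequate moduli spaces and geometrically reductive group schemes, *Algebr. Geom.* 1 (2014).

[BFP] E. Bayer-Fluckiger, U. First, R. Parimala, On the Grothendieck–Serre conjecture for classical groups, *J. London Math. Soc.* 106 (2022).

[Bl] J. Black, Zero cycles of degree one on principal homogeneous spaces, *J. Algebra* 334 (2011); arXiv:1009.4621.

[Če1] K. Česnavičius, Grothendieck–Serre in the quasi-split unramified case, *Forum Math. Pi* 10 (2022).

[Če2] K. Česnavičius, Problems about torsors over regular rings, arXiv:2201.06424.

[ČF] K. Česnavičius, R. Fedorov, Unramified Grothendieck–Serre for isotropic groups, preprint (2023).

[CJS] V. Cossart, U. Jannsen, S. Saito, *Desingularization: Invariants and Strategy*, Lecture Notes in Math. 2270 (2020).

[CO] J.-L. Colliot-Thélène, M. Ojanguren, Espaces principaux homogènes localement triviaux, *Publ. Math. IHÉS* 75 (1992).

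[CP] V. Cossart, O. Piltant, Resolution of singularities of threefolds in positive characteristic I, *J. Algebra* 320 (2008).

[CS] J.-L. Colliot-Thélène, J.-J. Sansuc, Principal homogeneous spaces under flasque tori: applications, *J. Algebra* 106 (1987).

[FP] R. Fedorov, I. Panin, A proof of the Grothendieck–Serre conjecture on principal bundles over regular local rings containing infinite fields, *Publ. Math. IHÉS* 122 (2015).

[Fu] W. Fulton, *Introduction to Toric Varieties*, Princeton (1993).

[GL] N. Guo, F. Liu, Grothendieck–Serre for constant reductive group schemes, arXiv:2301.12460.

[Gu1] N. Guo, The Grothendieck–Serre conjecture over semilocal Dedekind rings, *Transform. Groups* 27 (2022).

[Gu2] N. Guo, Grothendieck–Serre for quasi-split groups over two-dimensional regular local rings, arXiv:2611.29864.

[IT] L. Illusie, M. Temkin, Gabber's modification theorem (log smooth case), Exposé X in *Astérisque* 363–364 (2014).

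[Li] F. Liu, The unramified Grothendieck–Serre conjecture, arXiv:2609.20015.

[Ma] S. MacLane, A construction for absolute values in polynomial rings, *Trans. Amer. Math. Soc.* 40 (1936).

[Na] A. Nath, Compactification of reductive group schemes, arXiv:2601.22462.

[Ni] Y. Nisnevich, notes in *C. R. Acad. Sci. Paris Sér. I* 299 (1984) and 309 (1989).

[Pa] I. Panin, Proof of the Grothendieck–Serre conjecture on principal bundles over regular local rings containing a field, *Izv. Math.* 84 (2020).

[Po] D. Popescu, On a question of Swan, with an appendix by K. Česnavičius, *Algebr. Geom.* 6 (2019).

[Qu] D. Quillen, Projective modules over polynomial rings, *Invent. Math.* 36 (1976).

[RG] M. Raynaud, L. Gruson, Critères de platitude et de projectivité, *Invent. Math.* 13 (1971).

[Se] J.-P. Serre, Cohomologie galoisienne: progrès et problèmes, Séminaire Bourbaki 783, *Astérisque* 227 (1995).

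[SGA3] M. Demazure, A. Grothendieck, *Schémas en groupes*.

[SP] The Stacks Project.

[Tu] A. Tursunbaev, The Colliot-Thélène conjecture on the isotropy of quadratic forms, arXiv:2612.04284.
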